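\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{oss}[thm]{Remark}
\newtheorem{sett}[thm]{Setting}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\wL}{\widetilde{\Lambda}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\disc}{disc}

\title[Surface decompositions of deformed moduli spaces]{Surface decompositions of the deformations of moduli spaces of sheaves on K3 surfaces}
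\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $w$ be a Mukai vector of square $2$ on a K3 surface and let $m\neq 2$. We prove that every projective locally trivial deformation of the moduli space $M_{mw}$ is surface decomposable in the sense of Voisin, and hence is covered by Lagrangian subvarieties. There is no assumption on the Picard rank or on the degree, and the dimension $2m^{2}+2$ is unbounded. For $w^{2}>2$ we reduce the same statement to the case of manifolds of $K3^{[n]}$-type.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

A projective K3 surface is covered by curves, and curves are Lagrangian. A question going back to O'Grady asks whether every projective irreducible symplectic manifold is covered by Lagrangian subvarieties (see \cite{Vo3}). Such a covering would replace Lagrangian fibrations, which do not exist in Picard rank one. In \cite{Vo2} Voisin proposed a stronger property, which is a global form of the Darboux Theorem.

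\begin{defn}
\label{defn:sd}
A smooth projective variety $X$ of dimension $2n$ is \textit{surface decomposable} if there are smooth projective surfaces $\Sigma_{1},\dots,\Sigma_{n}$, a smooth projective variety $\Gamma$ and generically finite surjective morphisms
$$\phi:\Gamma\longrightarrow X,\qquad\psi:\Gamma\longrightarrow\Sigma_{1}\times\dots\times\Sigma_{n}$$
such that for every holomorphic $2$-form $\sigma$ on $X$ we have $\phi^{*}\sigma=\psi^{*}\sum pr_{i}^{*}\sigma_{i}$ for some holomorphic $2$-forms $\sigma_{i}$ on $\Sigma_{i}$. This is a birational property, and we use it for singular varieties as well.
\end{defn}

Hilbert schemes of points on K3 surfaces are surface decomposable, but the K3 surface disappears on a general projective deformation. Voisin showed that a decomposition nevertheless exists for most of the explicitly constructed families of Picard rank one, and asked whether it always exists. Her constructions use the projective geometry of each family.

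Both questions make sense for singular irreducible symplectic varieties. The basic examples are the moduli spaces $M_{v}$ of semistable sheaves on a K3 surface, for a non-primitive Mukai vector $v$ and a generic polarization (see \cite{KLS}, \cite{PR1}). Perego and Rapagnetta \cite{PR2} proved that the Mukai morphism $\lambda_{v}:v^{\perp}\longrightarrow H^{2}(M_{v},\Z)$ is a Hodge isometry. Hence the projective deformations of $M_{v}$ form infinitely many families of dimension $20$, whose very general members are not moduli spaces of sheaves on any K3 surface. We answer both questions for all these families, in infinitely many deformation classes.

\subsection{Notation and main results of the paper}

Let $m,k\geq 1$. A \textit{variety of type $(m,k)$} is a K\"ahler locally trivial deformation of a moduli space $M_{mw}$ as above, where $w$ is primitive and $w^{2}=2k$. It has dimension $2km^{2}+2$. If $m=1$ it is a manifold of $K3^{[k+1]}$-type. If $m\geq 2$ and $(m,k)\neq(2,1)$ it has terminal singularities and no symplectic resolution.

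\begin{thm}
\label{thm:main}
If $m\neq 2$, every projective variety of type $(m,1)$ is surface decomposable.
\end{thm}

Replacing some of the surfaces $\Sigma_{i}$ by general curves in them, as in \cite{Vo2}, we get the following.

\begin{cor}
If $m\neq 2$, every projective variety of type $(m,1)$ is covered by Lagrangian subvarieties, and by algebraically coisotropic subvarieties of any codimension between $1$ and $m^{2}+1$.
\end{cor}

For the other values of $k$ we show that the singular case follows from the smooth one.

\begin{thm}
\label{thm:red}
Let $k\geq 2$. If every projective manifold of $K3^{[k+1]}$-type is surface decomposable, then so is every projective variety of type $(m,k)$, for every $m$.
\end{thm}

The proofs run as follows. A polarized variety of type $(m,k)$ determines a positive definite sublattice $N$ of rank two of the Mukai lattice, containing $w$. The moduli spaces with Mukai vector $v\in N$ deform simultaneously, to varieties $U_{v}$. We show that exact triangles of stable objects give Lagrangian subvarieties of $U_{a}\times U_{b}\times U_{a+b}$ which dominate the three factors. This holds when $a$ and $b$ are orthogonal, and for some pairs which are almost orthogonal.

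We then define an Abelian group in which the class $[U]$ of a symplectic variety vanishes exactly when $U$ is surface decomposable. Each of the previous subvarieties gives a relation $[U_{a+b}]=[U_{a}]+[U_{b}]$. If $[U_{w}]=0$, the almost orthogonal pairs show that the sequence $[U_{xw}]$ is constant on a long interval. The orthogonal pairs give a linear recurrence, which carries this down to $x=0$. Finally, if $k=1$ a uniruled divisor in the fourfold $U_{w}$ gives $[U_{w}]=0$.

Several ingredients come from earlier work. The Lagrangian nature of spaces of exact triangles is a general principle (see \cite{BD}), of which Voisin's map between the varieties attached to a cubic fourfold \cite{Vo1} is an instance. Building decompositions from coisotropic subvarieties and Lagrangian subvarieties of triple products is the strategy of \cite{Vo2}. Deforming the derived category of a K3 surface by means of its Hilbert scheme is an idea of Markman and Mehrotra \cite{MM}.

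\begin{oss}
We do not prove the hypothesis of Theorem \ref{thm:red}, so Voisin's question is not settled here for $k\geq 2$. The type $(2,1)$ is left out because its singular locus has codimension $2$, so that Proposition \ref{prop:model} does not apply.
\end{oss}

We write $\wL$ for the Mukai lattice, $a\cdot b$ for its pairing, and we let $n(v):=v^{2}/2+1$. Notice that
\begin{equation}
\label{eq:n}
n(a+b)=n(a)+n(b)+a\cdot b-1.
\end{equation}

\section{Decomposable varieties}

This section develops the formal properties of surface decompositions. Moduli spaces play no role in it.

\subsection{Lagrangian tuples}

Let $K$ be an algebraically closed field of characteristic $0$. By a \textit{symplectic pair} we mean an irreducible $K$-variety $X$, up to birational equivalence, with a rational $2$-form $\sigma_{X}$ which is generically nondegenerate. Products carry the sum of the forms, and $\overline{X}:=(X,-\sigma_{X})$. A \textit{surface} is a symplectic pair of dimension $2$. A rational form is \textit{regular} if it is holomorphic on a smooth projective model. This can be checked after pull-back by a dominant map.

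We take points with values in a large algebraically closed extension $\mathbb{K}$ of $K$. For a point $x$ we let $T(x):=\mathrm{Der}_{K}(K(x),\mathbb{K})$ be the tangent space of its locus. We let $T(x/y)\subseteq T(x)$ be the subspace of the derivations which extend by zero on $K(y)$. Their dimensions are the transcendence degrees of $x$ over $K$ and over $K(y)$. Independence always means algebraic independence.

\begin{defn}
A tuple $(x_{1},\dots,x_{r})$ is \textit{Lagrangian} for $X_{1},\dots,X_{r}$ if each $x_{i}$ is a generic point of $X_{i}$, and $T(x_{1},\dots,x_{r})$ is a Lagrangian subspace of $\bigoplus T(x_{i})$.
\end{defn}

In other words, it is a generic point of a Lagrangian subvariety of the product which dominates each factor.

\begin{lem}
\label{lem:comp}
Let $(x,y)$ be Lagrangian for $X_{1},\dots,X_{r},Y$, and let $(y,z)$ be Lagrangian for $\overline{Y},Z_{1},\dots,Z_{s}$. If $x$ and $z$ are independent over $K(y)$, then $(x,z)$ is Lagrangian.
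\end{lem}

\proof By independence $T(x,y,z)=T(x,y)\times_{T(y)}T(y,z)$. Its projection $T(x,z)$ is then the composition of two linear Lagrangian relations, which is Lagrangian.\endproof

Any two generic points of $Y$ are conjugate under $\mathrm{Aut}(\mathbb{K}/K)$, so the hypothesis of the Lemma can always be arranged. We call this operation \textit{composition along $y$}.

\begin{defn}
Let $X$ and $Y$ be symplectic pairs.
\begin{enumerate}
 \item We write $X\sim Y$ if there are generically finite dominant maps from some variety to $X$ and to $Y$, under which $\sigma_{X}$ and $\sigma_{Y}$ have the same pull-back.
 \item $X$ is \textit{decomposable} if there is a Lagrangian tuple for $X$ and any number of surfaces.
 \item $X$ is \textit{surface connected} if $X\times\overline{X}$ is decomposable.
 \item $X$ is \textit{primitive} if its regular $2$-forms are exactly the constant multiples of $\sigma_{X}$.
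\end{enumerate}
\end{defn}

A surface $\Sigma$ is decomposable, by means of the diagonal of $\Sigma\times\overline{\Sigma}$. Products of decomposable pairs are decomposable, so decomposable pairs are surface connected.

\begin{lem}
\label{lem:cut}
Let $(x,s_{1},\dots,s_{r},y)$ be Lagrangian for $X,\Sigma_{1},\dots,\Sigma_{r},Y_{1},\dots,Y_{l}$, where the $\Sigma_{i}$ are surfaces. Suppose that there are rational functions $f_{i}$ on $\Sigma_{i}$ whose differentials form a basis of $T(s,y/x)^{*}$. Then $\overline{X}\sim\prod Y_{j}$.
\end{lem}

\proof The locus of the tuple has dimension $\dim(X)+r$. As it is Lagrangian, $\prod Y_{j}$ has the same dimension as $X$. Let $\Gamma$ be a component of a general level set of $(f_{1},\dots,f_{r})$ on this locus. Then $\Gamma$ is generically finite and dominant over $X$, and the forms $\sigma_{\Sigma_{i}}$ vanish on it. Hence $-\sigma_{X}=\sum\sigma_{Y_{j}}$ on $\Gamma$. This form is nondegenerate, so $\Gamma$ dominates $\prod Y_{j}$.\endproof

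\begin{cor}
\label{cor:sd}
If $X$ is decomposable of dimension $2n$, then $X\sim\Sigma_{1}\times\dots\times\Sigma_{n}$ for some surfaces $\Sigma_{i}$. If $X$ is also primitive, it is surface decomposable in the sense of Definition \ref{defn:sd}.
\end{cor}

\proof Let $(x,s)$ be Lagrangian for $X$ and some surfaces. Then $T(s/x)$ is isotropic in the sum of the symplectic planes $T(s_{i})$. Choose two independent rational functions on each surface. Every Lagrangian subspace is transverse to some coordinate Lagrangian subspace (see \cite{Ar}, \S 41). Hence we can select at most one of the two functions on each surface so as to get a basis of $T(s/x)^{*}$, and Lemma \ref{lem:cut} applies. If $\sigma_{X}$ is regular then so is $\sum\sigma_{\Sigma_{i}}$, and hence so is each summand.\endproof

\subsection{The group $\mathcal{W}$}

For surface connected $X$ and $Y$ we write $[X]=[Y]$ if $X\times\overline{Y}$ is decomposable. By Lemma \ref{lem:comp} this is an equivalence relation. The classes form an Abelian group $\mathcal{W}$ under product, with $[\overline{X}]=-[X]$. We have $[X]=0$ if and only if $X$ is decomposable.

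\begin{prop}
\label{prop:three}
Suppose that there is a Lagrangian tuple for $X,Y,Z$. If two of these pairs are surface connected, so is the third, and $[X]+[Y]+[Z]=0$.
\end{prop}

\proof Let $(x,y,z)$ be the tuple, and let $X$ and $Y$ be surface connected. There is a Lagrangian tuple $(x,x',s)$ for $\overline{X}$, $X$ and some surfaces, with $x'$ independent of $x$. Composing along $x$ we replace $x$ by a point $x'$ which is independent of $(y,z)$, at the cost of adding surfaces. Doing the same with $y$, we see that $X\times Y\times Z$ is decomposable. So is $\overline{X}\times\overline{Y}\times\overline{Z}$. Composing along a generic point of $X\times Y$ we find that $Z\times\overline{Z}$ is decomposable.\endproof

The next Lemma is our source of surface connected pairs.

\begin{lem}
\label{lem:trace}
Let $X$ be primitive, and suppose that $X\sim P\times Q$ with $\dim(P)>0$.
\begin{enumerate}
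 \item If $P$ is surface connected, then so are $X$ and $Q$.
 \item Suppose that $P$ is a surface, and that there is a Lagrangian tuple for $X,Y,\overline{Z}$, where $\dim(Z)=\dim(X)+\dim(Y)-2$. Then $Z\sim Q\times Y$.
\end{enumerate}
\end{lem}

\proof Let $x$ be generic in $X$, and let $(p_{i},q_{i})$ be the finitely many corresponding points of $P\times Q$, which are conjugate over $K(x)$. For each $i$ we have an orthogonal decomposition $T(x)=P_{i}\oplus Q_{i}$, where $P_{i}=T(x/q_{i})$ and $Q_{i}=T(x/p_{i})$. Let $\pi_{i}$ be the projector onto $P_{i}$.

The form $\sigma_{P}$ is regular, so $\sum\sigma_{P}(p_{i})$ is a regular form on $X$, and equals $c\sigma_{X}$ for some $c\in K$. This says that $\sum\pi_{i}=c\cdot\mathrm{id}$. Taking traces we get $c\neq 0$. Hence
$$\sum P_{i}=T(x),\qquad\bigcap Q_{i}=0.$$

For point (1), consider the Lagrangian tuples $(x_{0},x,s)$ for $\overline{X}$, $X$ and some surfaces. The diagonal is one of them. Choose one for which $V:=T(x/x_{0})$ has maximal dimension, and fix $i$. Replace $x$ by $(p_{i},q_{i})$. As in the previous proof, replace $p_{i}$ by a generic point $p'$ of $P$ which is independent of $(x_{0},x)$. Finally, replace $(p',q_{i})$ by a corresponding point $x'$ of $X$. We obtain a tuple of the same kind, and
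$$\dim T(x'/x_{0})=\dim(P)+\dim T(q_{i}/x_{0})=\dim(V+P_{i}).$$
By maximality $P_{i}\subseteq V$ for every $i$, so $V=T(x)$. Thus $x$ and $x_{0}$ are independent, and $X$ is surface connected. So is $Q$, by Proposition \ref{prop:three}.

For point (2), let $(x,y,z)$ be the tuple. The space $T(x,y/z)$ is a line. It is not contained in $T(y)$, since it is orthogonal to $T(x,y,z)$, which surjects onto $T(y)$. Hence its projection to $T(x)$ is not contained in $Q_{i}$ for some $i$. We conclude by applying Lemma \ref{lem:cut} to $(z,p_{i},q_{i},y)$.\endproof

\subsection{Specialization}

\begin{lem}
\label{lem:spec}
Let $\cX\longrightarrow\Delta$ be a smooth projective morphism over a polydisc. Suppose that each $H^{2,0}(X_{t})$ is spanned by a generically nondegenerate form $\sigma_{t}$. If the very general fiber is surface decomposable, then so is every fiber.
\end{lem}

\proof Let $2n$ be the dimension of the fibers. We claim that $X_{t}$ is surface decomposable if and only if there is an irreducible $\Gamma\subset X_{t}^{n+1}$ of dimension $2n$ such that
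\begin{itemize}
 \item $pr_{0}(\Gamma)=X_{t}$, and $\dim pr_{i}(\Gamma)\leq 2$ for $i\geq 1$;
 \item the form $\theta_{t}:=pr_{0}^{*}\sigma_{t}-\sum_{i\geq 1}pr_{i}^{*}\sigma_{t}$ vanishes on $\Gamma_{reg}$.
\end{itemize}
Such a $\Gamma$ dominates $\prod_{i\geq 1}pr_{i}(\Gamma)$, by nondegeneracy. Conversely, consider a decomposition $(\phi,\psi)$. Fixing general points on the other factors, we find a surface $\Sigma_{i}'$ in the source of $\psi$ which dominates $\Sigma_{i}$, and on which $\phi^{*}\sigma_{t}$ is the pull-back of $\sigma_{i}$. The base change to $\prod\Sigma_{i}'$ gives $\Gamma$.

The relative cycle space has countably many components, all proper over $\Delta$. One of them contains such a $\Gamma$ for a non-meager set of values of $t$, and so it surjects onto $\Delta$. Let $\gamma$ be the class of its cycles, let $H_{i}$ be the pull-back of a polarization by $pr_{i}$, and let $H=\sum H_{i}$. We have
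$$\gamma\cdot H_{0}^{2n}>0,\qquad\gamma\cdot H_{i}^{3}=0\ \ (i\geq 1),\qquad\gamma\cdot\theta_{t}\cdot\overline{\theta}_{t}\cdot H^{2n-2}=0.$$
The last equality holds for all $t$ by real analyticity. By positivity, every effective cycle of class $\gamma$ in any fiber has a component with the required properties.\endproof

\section{Moduli spaces associated with a polarization}

In this section we attach to a polarized variety of type $(m,k)$ finitely many moduli spaces on a K3 surface, and we construct correspondences between them. From now on $(m,k)\neq(2,1)$.

\subsection{Results on varieties of type $(m,k)$}

We will use the following known results.

\begin{thm}
\label{thm:known}
Let $X$ be a projective variety of type $(m,k)$ and $L$ a polarization.
\begin{enumerate}
 \item All flat deformations of $X$ are locally trivial. The Kuranishi space of $(X,L)$ is smooth of dimension $20$, and its period map is a local isomorphism.
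 \item There is an $O(\wL)$-orbit of isometric embeddings of $H^{2}(X,\Z)$ in $\wL$, with image $w^{\perp}$ for a primitive $w$ of square $2k$. It is constant in locally trivial families, and it contains $\lambda_{v}^{-1}$ if $X=M_{v}$.
 \item Two projective varieties of type $(m,k)$ are birational if there is a Hodge isometry between their second cohomology groups which respects these orbits.
\end{enumerate}
\end{thm}

Point (1) follows from \cite{Na}, \cite{BL} and the equality $b_{2}=23$ of \cite{PR2}. Points (2) and (3) combine \cite{PR2}, the computation of the monodromy group (\cite{Ma2} for $m=1$, \cite{OPR} in general) and the Global Torelli Theorem \cite{BL}. They apply to moduli spaces of Bridgeland semistable objects as well (see \cite{BM1}, \cite{Sa}).

We fix $(X,L)$ and an embedding as in (2). We let $\ell\in w^{\perp}$ be the class of $L$, and $N$ the saturation of $\Z w+\Z\ell$ in $\wL$. It is an even, positive definite lattice. We also fix a nonzero multiple $h$ of $\ell$ with $h^{2}=2d\geq 10$.

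\subsection{Admissible pairs}

\begin{defn}
Let $a,b\in N$ be linearly independent, and let $v=a+b$. The pair $(a,b)$ is \textit{admissible} if $a\cdot b\leq 0$, and if $z\cdot(v-z)\geq 2$ for every $z\in N\setminus\{0,a,v\}$ lying in the closed triangle with vertices $0,a,v$.
\end{defn}

The map $z\mapsto v-z$ shows that this condition is symmetric in $a$ and $b$.

\begin{lem}
\label{lem:adm}
The following pairs are admissible.
\begin{enumerate}
 \item Any two nonzero orthogonal vectors of $N$.
 \item The vectors $(x-1)w-th$ and $w+th$, where $t$ is a sufficiently large multiple of $k$, $\mu:=dt^{2}/k$, and $x$ is an integer with $\mu-2d-k<x\leq\mu$.
\end{enumerate}
\end{lem}

\proof For point (1), write $z=\alpha a+\beta b$ with $0\leq\beta\leq\alpha\leq 1$, so that
$$z\cdot(v-z)=\alpha(1-\alpha)a^{2}+\beta(1-\beta)b^{2}.$$
If $\beta=0$ or $\alpha=1$, this is the product of two positively proportional vectors of $N$, so it is at least $2$. Otherwise both summands are at least $1/2$, because $\alpha a^{2}$ and $\beta b^{2}$ are integers. Their sum is an integer. It is $1$ only if $a^{2}=b^{2}=2$ and $\alpha=\beta=1/2$, which gives $z^{2}=1$ and is impossible.

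For point (2), the product of the two vectors is $2k(x-1-\mu)<0$. Let $e$ be the index of $\Z w+\Z h$ in $N$. Let $z=\xi w+\eta th\in N$ lie in the triangle with vertices $0$, $w+th$, $xw$, and suppose that it is not a vertex. Then $\xi\in\frac{1}{e}\Z$, $\eta\in\frac{1}{et}\Z$, $0<\xi<x$ and
$$0\leq\eta\leq\min\Big(\xi,\frac{x-\xi}{x-1}\Big),\qquad q:=\frac{z\cdot(xw-z)}{2k}=\xi(x-\xi)-\mu\eta^{2}.$$
If $\xi<1$, then $q\geq\xi(x-\xi-\mu\xi)\geq\mu/e^{2}-O(1)$. If $\xi=1$, then $\eta\leq 1-1/et$ and $q\geq\mu/et-O(1)$. If $\xi>1$, then $q\geq(x-\xi)(\xi-\frac{\mu}{x-1})$. For large $t$ both factors are at least $1/2e$, and their sum is at least $x-2$. In all cases $q$ tends to infinity with $t$, uniformly in $x$ and $z$.\endproof

\begin{lem}
\label{lem:ineq}
Let $(a,b)$ be admissible. Write $v=a+b=g_{1}+\dots+g_{s}$, where $s\geq 2$ and the $g_{j}\in N$ are nonzero vectors of the cone spanned by $a$ and $b$. If some $g_{j}$ is in the interior of this cone, then $\sum n(g_{j})<n(v)$.
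\end{lem}

\proof Order the $g_{j}$ by their direction, from $a$ to $b$, and let $z_{j}=g_{1}+\dots+g_{j}$. For $j<s$ the point $z_{j}$ lies in the triangle with vertices $0,a,v$. It is not a vertex, since $z_{j}=a$ would force all the $g_{i}$ onto the boundary of the cone. Hence $z_{j}\cdot(v-z_{j})\geq 2$. The direction of $g_{j}$ lies between those of $z_{j}$ and $v-z_{j}$, so $g_{j}\cdot(v-z_{j})\geq 1$. Using (\ref{eq:n}) and $g_{1}=z_{1}$ we get
$$n(v)-\sum_{j}n(g_{j})=\sum_{j<s}\big(g_{j}\cdot(v-z_{j})-1\big)\geq 1.$$
\endproof

\subsection{The choice of the K3 surface}

\begin{sett}
\label{sett}
We fix $t$ and $\mu$ as in Lemma \ref{lem:adm}, with $\mu>m+2d+k$. Notice that $d$ divides $\mu$ and that $t\leq\mu$. We let $\mathcal{V}$ be the set of the nonzero vectors $xw+yh$ with $x,y\in\Z$ and $|x|,|y|\leq\mu$. We let $\rho$ be twice the maximal length of a vector of $\mathcal{V}$. We only consider admissible pairs with $a,b,a+b\in\mathcal{V}$.
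\end{sett}

For a K3 surface $S$ we let $Y:=S^{[k+1]}$, and we let $\Phi:D^{b}(S)\longrightarrow D^{b}(Y)$ be the functor whose kernel is the universal ideal sheaf $\mathcal{I}$. The map $\theta:=c_{1}\circ\Phi$ is a Hodge isometry from $(1,0,-k)^{\perp}$ to $H^{2}(Y,\Z)=H^{2}(S,\Z)\oplus\Z\delta$, where $\delta^{2}=-2k$.

\begin{lem}
\label{lem:S}
There are a projective K3 surface $S$ and an isometry $\wL\simeq\widetilde{H}(S,\Z)$, sending $w$ to $(1,0,-k)$ and $N$ to algebraic classes, such that:
\begin{enumerate}
 \item the class $\theta(\ell)$ is ample on $Y$;
 \item there is $\varsigma\in\mathrm{Stab}^{\dagger}(S)$ whose central charge $Z$ is the orthogonal projection to $N_{\mathbb{R}}$ followed by an isometry $N_{\mathbb{R}}\simeq\C$;
 \item every $\varsigma$-stable object with $|Z|\leq\rho$ has its Mukai vector in $N$.
\end{enumerate}
\end{lem}

\proof The argument for (1) is similar to one in \cite{DM}. Identify $w^{\perp}$ with the sum of the K3 lattice and $\Z\delta$. Write $\ell=\alpha H-\beta\delta$, with $\alpha>0$ and $H=f+ef'$, where $f,f'$ is a standard basis of a hyperbolic plane. The transvection
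$$f\mapsto f+j\delta+kj^{2}f',\qquad f'\mapsto f',\qquad\delta\mapsto\delta+2kjf'$$
extends to $\wL$ and fixes $w$. If $\alpha$ divides $j$, it preserves the shape of $\ell$ and the number $\alpha$, and it replaces $\beta$ by $\beta-\alpha j$. We may therefore take $\beta$ as large as we like. Then $e$ is large too, since $d_{0}:=\ell^{2}/2=e\alpha^{2}-k\beta^{2}$. Choose $S$ with $\Pic(S)=\Z H$ and $H$ ample, and identify $w^{\perp}$ with $H^{2}(Y,\Z)$ by $\theta$.

The class $H-\epsilon\delta$ is ample for small $\epsilon>0$. Suppose that $\ell$ is not ample. By Theorem 12.1 of \cite{BM2} there is an integral class $y=cH-j\delta$ with $c,j>0$, $y\cdot\ell\leq 0$ and $0<D:=kj^{2}-ec^{2}\leq C$, where $C$ only depends on $k$. The inequality $y\cdot\ell\leq 0$ gives $(ec\alpha)^{2}\leq(ec^{2}+D)(e\alpha^{2}-d_{0})$, so $c^{2}d_{0}\leq\alpha^{2}D$. Hence
$$0<k(\alpha j-c\beta)(\alpha j+c\beta)=\alpha^{2}D+c^{2}d_{0}\leq 2\alpha^{2}C,$$
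which is impossible for large $\beta$.

The algebraic Mukai lattice of $S$ has signature $(2,1)$ and discriminant $2e$. So the component in $N^{\perp}$ of an algebraic class $u\notin N$ has square at most $-2e/\disc(N)$. If $u^{2}\geq-2$, its projection to $N_{\mathbb{R}}$ has square at least $2e/\disc(N)-2$, which exceeds $\rho^{2}$ for large $e$. In particular no $(-2)$-class is orthogonal to $N$, so $\varsigma$ exists by \cite{Br}. Point (3) follows, as stable objects have $u^{2}\geq-2$.\endproof

For $v\in\mathcal{V}$ we now let $M_{v}$ be the moduli space of $\varsigma$-semistable objects of class $v$, and $M^{s}_{v}$ its stable locus. By Lemma \ref{lem:S} the stability condition $\varsigma$ is $v$-generic. By \cite{BM1}, \cite{BM2} and \cite{Sa} we then have the following.
\begin{itemize}
 \item $M_{v}$ is a normal, irreducible, projective symplectic variety of dimension $2n(v)$, and $M_{v}\setminus M^{s}_{v}$ has codimension at least $2$.
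 \item If $u\in N$ is nonzero and orthogonal to $v$, then one of $\pm\lambda_{v}(u)$ is ample.
 \item Suppose that $v$ is not twice a vector of square $2$. Then $M_{v}$ is a locally factorial variety of the type given by $v$, and $M_{v}\setminus M^{s}_{v}$ has codimension at least $4$.
\end{itemize}
As $h^{2}\geq 10$, the last point only excludes $v=\pm 2w$ for $k=1$.

\subsection{Extensions of stable objects}

Universal families exist \'etale locally, and we pass to \'etale covers without comment. Consider a family $E$ of objects of $D^{b}(S)$ over a smooth variety $T$. The component of $ch_{2}(E)$ in $H^{2}(\cO_{S})\otimes\Omega^{2}_{T}$ defines a $2$-form $\tau(E)$ on $T$. It is additive in exact triangles, and on a moduli space of stable objects it is Mukai's symplectic form.

\begin{lem}
\label{lem:rank}
Suppose that for all $t$ in a Zariski dense subset of $T$ the object $E_{t}$ is an iterated extension of stable objects of given phases and of classes $g_{1},\dots,g_{s}$. Then $\tau(E)$ has rank at most $2\sum n(g_{j})$.
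\end{lem}

\proof Such extensions form a bounded family. Hence after a dominant base change $E$ is an iterated extension of families $G_{j}$ of stable objects. Then $\tau(E)=\sum\tau(G_{j})$, and $\tau(G_{j})$ comes from a variety of dimension $2n(g_{j})$.\endproof

Let $(a,b)$ be admissible, $v=a+b$ and $\kappa:=-a\cdot b\geq 0$. We order the pair and choose the phases so that $\phi_{a}<\phi_{v}<\phi_{b}<\phi_{a}+1$. For $A\in M^{s}_{a}$ and $B\in M^{s}_{b}$ the group $\Ext^{i}(B,A)$ vanishes unless $i=1,2$, and $\chi(B,A)=\kappa$. It follows that every component of the degeneracy locus
$$Z_{a,b}:=\{(A,B)\in M^{s}_{a}\times M^{s}_{b}\,|\,\Ext^{1}(B,A)\neq 0\}$$
has codimension at most $\kappa+1$.

\begin{lem}
\label{lem:stable}
Let $(a,b)$ be admissible.
\begin{enumerate}
 \item Let $A\to E\to B$ be a family of non-split extensions over an irreducible $T$, with $A_{t}\in M^{s}_{a}$ and $B_{t}\in M^{s}_{b}$. If $\tau(E)$ has rank at least $2n(v)$, then the general $E_{t}$ is stable and $T$ dominates $M_{v}$.
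 \item This is the case if $T$ dominates a component of $Z_{a,b}$. All such components have codimension exactly $\kappa+1$.
\end{enumerate}
\end{lem}

\proof The stable factors of $E_{t}$ have phases in $[\phi_{a},\phi_{b}]$, so they satisfy $|Z|\leq\rho$. Their classes therefore lie in $N$, in the cone spanned by $a$ and $b$. Suppose that they all lie on its boundary. Then the Harder--Narasimhan factor of phase $\phi_{b}$ has class $b$ and maps isomorphically to $B$, so the extension splits. This is excluded, so point (1) follows from Lemmas \ref{lem:ineq} and \ref{lem:rank}.

On a subvariety of codimension $c$ of $M^{s}_{a}\times M^{s}_{b}$ the form $\tau(A)+\tau(B)$ has rank at least
$$2(n(a)+n(b)-c)=2n(v)+2(\kappa+1-c).$$
So (1) applies. The rank is then at most $2n(v)$, which gives $c=\kappa+1$.\endproof

\begin{prop}
\label{prop:dom}
If $(a,b)$ is one of the pairs of Lemma \ref{lem:adm}, then some component of $Z_{a,b}$ dominates both $M_{a}$ and $M_{b}$.
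\end{prop}

\proof \textbf{Orthogonal pairs.} For any $B$, the determinant of $\RHom(B,-)$ is a nontrivial line bundle on $M^{s}_{a}$, as its class is $\pm\lambda_{a}(b)$. Hence $Z_{a,b}$ has a component dominating $M_{b}$. By Lemma \ref{lem:stable}, the locus
$$\{(E,B)\in M^{s}_{v}\times M^{s}_{b}\,|\,\Hom(E,B)\neq 0\}$$
then has a component $Z'$ dominating $M_{v}$ and $M_{b}$. The complex $\RHom(E,B)$ lies in degrees $0,1$ and $\chi(E,B)=-b^{2}$, so $Z'$ has codimension at most $b^{2}+1$.

Let $(E,B)\in Z'$ be very general, and complete a nonzero map to a triangle $F\to E\to B$. We claim that $F$ is semistable. Its phases lie in $[\phi_{b}-1,\phi_{v}]$. Let $F_{1}\to F\to F_{2}$ be the triangle in which $F_{1}$ has phases at least $\phi_{a}$ and $F_{2}$ has phases less than $\phi_{a}$. As $F$ has class $a$, we have $F_{1}\neq 0$. Let $E_{2}$ be the cone of $F_{1}\to E$. It is nonzero, because the map $E\to B$ is.

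The triangles $F_{2}\to E_{2}\to B$ and $E\to E_{2}\to F_{1}[1]$ show that $E_{2}$ has phases in $[\phi_{v},\phi_{b}]$, while $F_{1}$ has phases in $[\phi_{a},\phi_{v}]$. Now $\tau(E)$ has rank $2n(v)$. By Lemmas \ref{lem:ineq} and \ref{lem:rank}, all stable factors of $F_{1}$ and $E_{2}$ lie on the boundary of the cone. So $F_{1}$ is semistable of class $a$, and $F_{2}=0$. This proves the claim.

On a generically finite cover of $Z'$, the form $\tau(F)=\tau(E)-\tau(B)$ has rank at least $2(n(v)+n(b)-b^{2}-1)=2n(a)$. By (\ref{eq:n}), the factors of a strictly semistable object of class $a$ satisfy $\sum n(g_{j})<n(a)$. So the general $F$ is stable, and these objects dominate $M_{a}$. As $(F,B)\in Z_{a,b}$, we are done.

\textbf{The other pairs.} Let $a=(x-1)w-th$ and $b=w+th$. We fix the sign of $h$ and normalize the phases so that $-h,w,h$ have phases $0,\frac{1}{2},1$. The previous case and Lemma \ref{lem:stable} give two families of triangles of stable objects
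$$W\longrightarrow B\longrightarrow P,\qquad P[-1]\longrightarrow A\longrightarrow G,$$
where $W,P,G$ have classes $w$, $th$, $(x-1)w$. Each family dominates its three moduli spaces. Hence their fiber product over $M_{th}$ has a component dominating both $M_{a}$ and $M_{b}$.

On this component the composition $B\to P\to A[1]$ is not zero. Otherwise the nonzero map $P\to A[1]$ would factor through $W[1]$, whereas $\Hom(W,A)=0$ since $\phi_{a}<\frac{1}{2}$. So this component maps to $Z_{a,b}$.\endproof

\section{Deformation of the moduli spaces}

We now deform the spaces $M^{s}_{v}$ and their correspondences in the $20$ directions along which $N$ stays algebraic. The surface $S$ does not follow these deformations, but $Y$ does, so we first move all objects to $Y$.

\subsection{The spaces $\cU_{v}$}

By \cite{Ad} (see also \cite{MM}) the functor $\Phi$ is a $\mathbb{P}^{k}$-functor. Explicitly, there is a class $\varepsilon$ such that $\Ext^{2}(\mathcal{I},\mathcal{I})=HH^{2}(S)\oplus\C\varepsilon$, and for all $E,F\in D^{b}(S)$ we have
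\begin{equation}
\label{eq:P}
\Ext^{*}(\Phi E,\Phi F)=\bigoplus_{i=0}^{k}\Ext^{*}(E,F)\cdot\varepsilon^{i}.
\end{equation}

\begin{lem}
\label{lem:semireg}
If $E\in M^{s}_{v}$, then $\Phi E$ is semiregular.
\end{lem}

\proof The semiregularity map $\Ext^{2}(\Phi E,\Phi E)\to HH_{-2}(Y)$ is Serre dual to the degree $2k$ part of the ring morphism $HH^{*}(Y)\to\Ext^{*}(\Phi E,\Phi E)$ (see \cite{Ca}). We have to show that this part is surjective. By (\ref{eq:P}) the group $\Ext^{2k}$ is spanned by products of classes of degree $2$, so it is enough to prove surjectivity in degree $2$.

In degree $2$ the map factors through $\Ext^{2}(\mathcal{I},\mathcal{I})$. This space surjects onto $\Ext^{2}(E,E)\oplus\C\varepsilon$, because $HH^{2}(S)\to\Ext^{2}(E,E)$ is dual to the map $\mathrm{id}_{E}\mapsto v\neq 0$. Both $HH^{2}(Y)$ and $\Ext^{2}(\mathcal{I},\mathcal{I})$ have dimension $23$, so it remains to see that the map between them is injective.

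An element of its kernel annihilates the image of $HH_{*}(S)$ in $HH_{*}(Y)$ (see \cite{AT}, Section 6). By \cite{CRV} we may write it as
$$(\gamma,\xi,\pi)\in H^{2}(\cO_{Y})\oplus H^{1}(T_{Y})\oplus H^{0}(\wedge^{2}T_{Y}),$$
acting by contraction. The image of the symplectic form of $S$ lies in $\bigoplus H^{q}(\Omega_{Y}^{q+2})$, and its component for $q=0$ is a symplectic form on $Y$. The components of the contraction in $H^{0}(\cO_{Y})$, $H^{1}(\Omega^{1}_{Y})$ and $H^{2}(\Omega^{2}_{Y})$ then give in turn $\pi=0$, $\xi=0$ and $\gamma=0$.\endproof

Let $\cY\longrightarrow\Spec(R_{0})$ be the universal deformation of $(Y,\theta(\ell))$, where $R_{0}=\C[[t_{1},\dots,t_{20}]]$. By \cite{Ma1} there is $\beta\in\mathbb{Q}\delta$ such that the map $u\mapsto ch(\Phi u)\exp(\beta)$ is equivariant for a finite index subgroup of the stabilizer of $w$ in $O(\wL)$, which acts on $H^{*}(Y,\mathbb{Q})$ by monodromy operators. For $v\in N$ the class $ch(\Phi v)\exp(\beta)$ is then fixed by a finite index subgroup of the polarized monodromy group. By the theorem of the fixed part it remains a Hodge class along $\cY$.

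The class $\beta$ defines a gerbe on $\cY$, whose Brauer class is trivial on $Y$. Let $\cU\longrightarrow\Spec(R_{0})$ be the algebraic space of simple twisted perfect complexes on the fibers of $\cY$ without negative self-extensions (see \cite{Li}, \cite{Re}). The Semiregularity Theorem (\cite{Pr}, and Theorems 1.1 and 4.1 of \cite{Pe}) states that $\cU$ is smooth over the base at every semiregular complex whose twisted Chern character remains Hodge.

By Lemma \ref{lem:semireg} this applies to $\Phi E$ for every $E\in M^{s}_{v}$. By (\ref{eq:P}) the functor $\Phi$ preserves $\Hom$ and $\Ext^{1}$ between these objects, so it embeds $M^{s}_{v}$ as an open subset of the closed fiber of $\cU$. We choose a connected, quasi-compact, open subspace $\cU_{v}\subseteq\cU$ which is smooth over $R_{0}$ and has closed fiber $M^{s}_{v}$.

Fix a generator of $H^{2}(\cY,\cO_{\cY})\simeq R_{0}$. As before, $ch_{2}$ associates a relative $2$-form $\tau$ with every family of twisted complexes, and $\tau$ is additive in exact triangles. Since $\theta$ is a Hodge isometry, the Grothendieck--Riemann--Roch Theorem allows us to normalize the generator so that $\tau(\Phi E)=\tau(E)$. So $\tau$ is nondegenerate along $M^{s}_{v}$.

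\subsection{Projective models}

Let $R=\C[[t]]$, let $R_{0}\to R$ be a local morphism of $\C$-algebras, and let $K$ be an algebraic closure of $\C((t))$. We keep the notation $\cU_{v}$ for the connected component of the base change which contains $M^{s}_{v}$. Its fiber over $K$ is a symplectic pair $U_{v}$ of dimension $2n(v)$. The shift functor gives $U_{-v}=\overline{U}_{v}$.

\begin{prop}
\label{prop:model}
Let $v\in\mathcal{V}$, and if $k=1$ suppose that $v\neq\pm 2w$.
\begin{enumerate}
 \item There is a flat projective deformation $\cX_{v}$ of $M_{v}$ over $R_{0}$, polarized by a class of $\lambda_{v}(v^{\perp}\cap N)$, whose formal completion agrees along $M^{s}_{v}$ with that of $\cU_{v}$.
 \item Its fiber $X_{v}$ over $K$ satisfies $X_{v}\sim U_{v}$, and both are primitive.
 \item The family $\cX_{mw}$ is the universal polarized deformation of $M_{mw}$.
\end{enumerate}
\end{prop}

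\proof \textbf{Proof of (1).} Let $j:M^{s}_{v}\to M_{v}$ be the inclusion. The variety $M_{v}$ is Cohen--Macaulay and the complement of $M^{s}_{v}$ has codimension at least $3$, so $j_{*}\cO=\cO$ and $R^{1}j_{*}\cO=0$. Hence the direct image by $j$ of a flat infinitesimal deformation of $M^{s}_{v}$ is a flat deformation of $M_{v}$. For the same reason, and as $M_{v}$ is locally factorial, the direct image of a line bundle on such a deformation is a line bundle.

Let $u\in\Z w+\Z h$ be nonzero and orthogonal to $v$. Sections of $\cU_{w}$ and $\cU_{h}$ give a twisted complex $P$ on $\cY$ whose restriction to $Y$ has class $\Phi u$. The determinant of $\RHom(P,-)$ is a line bundle on $\cU_{v}$. By (\ref{eq:P}) its class on $M^{s}_{v}$ is $\pm(k+1)\lambda_{v}(u)$. So our formal deformation of $M_{v}$ carries an ample line bundle, and it is algebraizable.

\textbf{Proof of (2).} We work over $R$. A rational function on $\cU_{v}$ is the quotient of two sections of a line bundle. The formal completions of the bundle and of the sections extend by $j_{*}$, and they are algebraic on $\cX_{v}$ by the Grothendieck Existence Theorem. So the function field of $\cU_{v}$ is contained in that of $\cX_{v}$, inside the fraction field of the complete local ring at a point of $M^{s}_{v}$. We get a dominant, generically finite map $X_{v}\dashrightarrow U_{v}$.

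By Theorem \ref{thm:known} the family $\cX_{v}$ is locally trivial. Its relative symplectic form spans the regular $2$-forms of $X_{v}$. It also generates the formal relative $2$-forms along $M^{s}_{v}$, because $h^{0}(\Omega^{2}_{M^{s}_{v}})=1$. So up to a unit it is the pull-back of $\tau$, and (2) follows.

\textbf{Proof of (3).} Let $v=mw$. Both deformation spaces are smooth of dimension $20$, so it is enough to prove that the Kodaira--Spencer map is injective. Let $\xi\in H^{1}(T_{Y})$ be in its kernel. Choose a general complete intersection surface $B\subset M_{v}$. It lies in $M^{s}_{v}$, and $\tau_{|B}\neq 0$.

Let $F$ be the universal twisted complex on $Y\times B$. Then $F\otimes F^{\vee}$ extends to $Y_{\xi}\times B$, where $Y_{\xi}$ is the first order deformation given by $\xi$. So the contraction of $\xi$ with $c:=ch_{2}(F\otimes F^{\vee})$ vanishes. As $F$ has rank $-v\cdot w\neq 0$, the component of $c$ in $H^{0,2}(Y)\otimes H^{2,0}(B)$ is a nonzero multiple of $\overline{\sigma}_{Y}\otimes\tau$. Since $c$ is real, its component in $H^{2,0}(Y)\otimes H^{0,2}(B)$ is a nonzero multiple of $\sigma_{Y}\otimes\overline{\tau}$. The component of the contraction in $H^{1,1}(Y)\otimes H^{0,2}(B)$ then gives $\xi\lrcorner\sigma_{Y}=0$, so $\xi=0$.\endproof

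\subsection{The correspondences}

Let $(a,b)$ be admissible, and let $\cZ\subset\cU_{a}\times_{R}\cU_{b}$ be the locus where $\Ext^{1}(B,A)\neq 0$. By (\ref{eq:P}), near a point of the closed fiber $\RHom(B,A)$ is represented by a complex
\begin{equation}
\label{eq:complex}
\cO^{r}\stackrel{d_{1}}{\longrightarrow}\cO^{r+\kappa}\longrightarrow\cdots
\end{equation}
starting in degree $1$. There $\cZ$ is the locus where $d_{1}$ is not injective. So its components have codimension at most $\kappa+1$, and its closed fiber is $Z_{a,b}$.

\begin{prop}
\label{prop:corr}
If $(a,b)$ is one of the pairs of Lemma \ref{lem:adm}, there is a Lagrangian tuple for $U_{a},U_{b},\overline{U}_{a+b}$.
\end{prop}

\proof Let $Z$ be the component given by Proposition \ref{prop:dom}. By Lemma \ref{lem:stable} it has codimension $\kappa+2$ in $\cU_{a}\times_{R}\cU_{b}$. So it lies in a component of $\cZ$ of codimension $\kappa+1$ which dominates $\Spec(R)$. Let $\cO'$ be the discrete valuation ring of a point of the normalization of this component lying over the generic point of $Z$.

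A primitive vector of $\ker(d_{1})$ over $\cO'$ defines an extension $A\to E\to B$. Its reduction is the image by $\Phi$ of a non-split extension. By Lemma \ref{lem:stable} the reduction of $E$ is a generic point of $M^{s}_{a+b}$, so $E$ is a point of $\cU_{a+b}$.

The three objects have generic reductions, so they are generic in $U_{a}$, $U_{b}$ and $U_{a+b}$. We have $\tau(A)+\tau(B)-\tau(E)=0$. The transcendence degree of $(A,B,E)$ is $2n(a)+2n(b)-\kappa-1$, which equals $n(a)+n(b)+n(a+b)$.\endproof

\section{The proofs of Theorems \ref{thm:main} and \ref{thm:red}}

We write $U(x,y)$ for $U_{xw+yh}$. The variety $X_{w}$ is a geometric fiber of a complex algebraic family of manifolds of $K3^{[k+1]}$-type. Hence, up to a change of the algebraically closed base field, it is isomorphic to a closed fiber of this family. So the results on these manifolds apply to it.

\subsection{The case of $U_{w}$}

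\begin{prop}
\label{prop:w}
If $k=1$, then $U_{w}$ is decomposable.
\end{prop}

\proof As $M^{s}_{w}=M_{w}$ is proper, the formal isomorphism of Proposition \ref{prop:model} comes from a morphism $\cX_{w}\to\cU_{w}$ (see \cite{HR}). By \cite{CMP} every projective manifold of $K3^{[2]}$-type contains a uniruled divisor. Let $D\subset X_{w}$ be an irreducible one. The form $\tau$ has rank $2$ on $D$, and it descends to the base $\Sigma$ of the maximal rationally connected fibration of a resolution of $D$. So $\Sigma$ is a surface, and the general fiber is a rational curve. We claim that
\begin{equation}
\label{eq:split}
U(1,1)\sim\Sigma\times U(0,1).
\end{equation}

Consider the complex (\ref{eq:complex}) for the pair $(w,h)$, on the product of $\cX_{w}$ with the local scheme of $\cU_{h}$ at the generic point of $M^{s}_{h}$. Here $\kappa=0$ and $Z_{w,h}$ has codimension $1$, so $\det(d_{1})$ defines a relative Cartier divisor supported on $\cZ$. On the closed fiber it is effective of class $\pm\lambda_{w}(h)$, so it is relatively ample.

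Let $x\in D$ and $B\in U_{h}$ be independent generic points, and let $s\in\Sigma$ be the image of $x$. By ampleness, the rational curve over $s$ contains a point $A$ with $\Ext^{1}(B,A)\neq 0$. We choose $A$ and a non-split extension $A\to E\to B$ which are algebraic over $K(s,B)$. Then
$$\tau(E)=\sigma_{\Sigma}(s)+\tau(B)=\tau(x)+\tau(B).$$

We have to check that $E$ lies in $U(1,1)$. After a finite extension of $R$, let $\mathcal{D}$ be the closure of $D$ in $\cX_{w}$. Normalize $\mathcal{D}\times_{R}\cU_{h}$ in a finite extension of its function field over which $A$ and $E$ are defined. After a further extension of $R$, the closed fiber of this normalization is generically reduced. Let $\cO'$ be the local ring at one of its generic points.

The point $A$ extends over $\cO'$ by properness. We rescale the class of the extension so that its reduction $E_{0}$ is defined and non-split. The reduction of $(x,B)$ is a generic point of $D_{0}\times M_{h}$, for a divisor $D_{0}\subset M_{w}$. So $\tau(E_{0})$ has rank $2+2n(h)=2n(w+h)$. By Lemma \ref{lem:stable} we get $E_{0}\in M^{s}_{w+h}$, and hence $E\in U(1,1)$. As $\sigma_{\Sigma}(s)+\tau(B)$ is nondegenerate, this proves (\ref{eq:split}).

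By point (1) of Lemma \ref{lem:trace}, the pairs $U(1,1)$ and $U(0,1)$ are surface connected. By (\ref{eq:split}) they have the same class in $\mathcal{W}$. Propositions \ref{prop:corr} and \ref{prop:three} for the pair $(w,h)$ now show that $U_{w}$ is surface connected and that $[U_{w}]=0$.\endproof

\subsection{From $U_{w}$ to $U_{mw}$}

\begin{prop}
\label{prop:mw}
For any $k$, if $U_{w}$ is decomposable then so is $U_{mw}$.
\end{prop}

\proof We will use Propositions \ref{prop:corr} and \ref{prop:three} repeatedly. Notice that $w+h$ is orthogonal to $dw-kh$.

\textit{Step 1: the pair $U_{v}$ is surface connected for every $v\in\mathcal{V}$.} By Corollary \ref{cor:sd} we have $U_{w}\sim\Sigma\times P$, where $\Sigma$ is a surface and $P$ is a product of $k\geq 1$ surfaces. Point (2) of Lemma \ref{lem:trace} for the pair $(w,yh)$ gives $U(1,y)\sim P\times U(0,y)$. By point (1) of the same Lemma, $U(0,y)$ is surface connected for every $y\neq 0$. The pairs $(xw,yh)$ then show that for $x\neq 0$ the pair $U(x,y)$ is surface connected if and only if $U(x,0)$ is. In this case we say that $x$ is \textit{good}.

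We have also obtained $U(1,1)\sim\Sigma'\times P'$, where $\Sigma'$ is a surface and $P'$ is the product of $U(0,1)$ with $k-1$ surfaces. Point (2) of Lemma \ref{lem:trace} for the pair $(w+h,dw-kh)$ gives
$$U(d+1,1-k)\sim P'\times U(d,-k).$$
As $P'$ is surface connected, point (1) shows that $d$ is good.

For $1\leq i\leq\mu-d$, the pair $(iw+ih,dw-kh)$ now shows that $i$ is good if and only if $i+d$ is good. In particular $\mu$ is good. The pairs in point (2) of Lemma \ref{lem:adm} then show that all the integers in $[\mu-2d-k,\mu]$ are good. Hence all the integers in $[1,\mu]$ are good, and so are their opposites.

\textit{Step 2: the recurrence.} Let $p(x):=[U(x,0)]$ and $r(y):=[U(0,y)]$, with $p(0)=r(0)=0$. These are odd functions, we have $p(1)=0$, and
$$[U(x,y)]=p(x)+r(y).$$
The pairs in point (2) of Lemma \ref{lem:adm} give
$$p(x)=\big(p(x-1)-r(t)\big)+\big(p(1)+r(t)\big)=p(x-1),$$
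so $p$ is constant on $[\mu-2d-k,\mu]$.

Let now $d+k\leq i\leq\mu-d$. The orthogonal pairs $(i(w+h),dw-kh)$ and $((i-k)(w+h),kh-dw)$ give
\begin{align*}
p(i+d)+r(i-k)&=p(i)+r(i)+[U(d,-k)],\\
p(i-k-d)+r(i)&=p(i-k)+r(i-k)-[U(d,-k)].
\end{align*}
Adding them we get
$$p(i-k-d)=p(i)+p(i-k)-p(i+d).$$
By descending induction on $i$, the function $p$ is constant on $[0,\mu]$. Hence $p(m)=p(0)=0$.\endproof

\subsection{Conclusion}

Suppose that $k=1$, or that the hypothesis of Theorem \ref{thm:red} holds. We show that the variety $X$ fixed in Section 3 is surface decomposable.

Let $\cX\to B$ be an algebraic family of polarized varieties of type $(m,k)$, over a smooth irreducible base, whose completion at a point $0$ is the universal polarized deformation of $M_{mw}$. By point (3) of Proposition \ref{prop:model} we may identify $\widehat{\cO}_{B,0}$ with $R_{0}$. We choose the morphism $R_{0}\to\C[[t]]$ so that it sends local coordinates of $B$ to algebraically independent series. Then $X_{mw}$ is a base change of the geometric generic fiber of $\cX$.

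The pair $U_{w}$ is decomposable: by Proposition \ref{prop:w} if $k=1$, and because $U_{w}\sim X_{w}$ otherwise. By Proposition \ref{prop:mw} the pair $U_{mw}$ is decomposable. By Proposition \ref{prop:model} and Corollary \ref{cor:sd}, the variety $X_{mw}$ is then surface decomposable. Spreading out, so are the fibers of $\cX$ over a Zariski open dense subset $B'\subseteq B$.

The period map from $B'$ to the arithmetic quotient of the period domain of $N^{\perp}$ is algebraic by Borel's Theorem. It is dominant by point (1) of Theorem \ref{thm:known}. By point (3) of the same Theorem, the very general fiber of the Kuranishi family of $(X,L)$ is birational to a fiber over $B'$, so it is surface decomposable. This family is locally trivial, so it has a simultaneous projective resolution (see \cite{BL}). Lemma \ref{lem:spec} then shows that $X$ is surface decomposable. This proves Theorems \ref{thm:main} and \ref{thm:red}.\qed

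\end{document}
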